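\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\step}[1]{\smallskip\noindent$\blacktriangleright$ {\bf #1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\begin{center}
{\large\bf RIGIDITY OF KADOMTSEV-PETVIASHVILI MULTI-LINE SOLITONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 15pt
{\bf ABSTRACT}
\begin{enumerate}
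\item[]{\small We classify the global solutions of the Kadomtsev-Petviashvili II equation which stay exponentially localized along finitely many lines moving at supersonic speeds. They are exactly the multi-line solitons of the totally nonnegative Grassmannians. No smallness, sign condition, asymptotic profile, or spectral information is assumed. In particular, we obtain a Liouville theorem for the line soliton among solutions of any size, and a classification of the travelling waves with finitely many supersonic ends.}
\end{enumerate}

\tableofcontents

\section{Introduction}

Solitons of the Korteweg-de Vries (KdV) equation can be recognized without a formula: they are the solutions which do not disperse. Martel and Merle proved Liouville theorems of this kind near a soliton and derived asymptotic stability from them \cite{MM01}. See \cite{LM03} for related results, and \cite{F20} for a characterization of KdV multi-solitons by non dispersion.

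We study the same question for the Kadomtsev-Petviashvili II (KPII) equation, written as the system
\be\label{E:KP}
-4u_{x_3}+u_{x_1x_1x_1}+6uu_{x_1}+3v_{x_2}=0,\qquad v_{x_1}=u_{x_2},
\ee
where $x_3$ is the time. Its solitons are webs of line waves. Put $\theta(x,\lambda)=\lambda x_1+\lambda^2x_2+\lambda^3x_3$. Given reals $\kappa_1<\cdots<\kappa_M$ and a full rank $N\times M$ matrix $A$ whose maximal minors $\Delta_I(A)$ are nonnegative, the {\bf $\mathbf{Gr(N,M)_{\ge0}}$ KP soliton} is
\be\label{E:soliton}
\begin{gathered}
u=2\partial_{x_1}^2\ln\tau,\qquad v=2\partial_{x_1}\partial_{x_2}\ln\tau,\\
\tau(x)=\sum_{|I|=N}\Delta_I(A)\prod_{i,j\in I,\ i<j}(\kappa_j-\kappa_i)\ \exp\sum_{i\in I}\theta(x,\kappa_i).
\end{gathered}
\ee
We count $u=v=0$ as the case $M=0$. The patterns of these solutions were classified in \cite{BC06,CK08}, and Kodama and Williams showed that, among such Wronskians, nonnegativity of the minors is what regularity requires \cite{KW13}. Building on work of Boiti, Pempinelli, Pogrebkov, and Prinari (see \cite{BPP14}), Wu constructed the inverse scattering theory for small perturbations of $\mathrm{Gr}(N,M)_{>0}$ solitons and deduced their $L^\infty$-stability \cite{Wu21,Wu22}. Stability of the line soliton is studied in \cite{M15,P24}, and spectral stability of the Y-shaped soliton in \cite{M26}. In the decaying class, non dispersive solutions are excluded in \cite{dBM04} and large localized data scatter \cite{C26}. A path integral representation for data which do not decay in all directions was recently found in \cite{QR26}.

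The results on multi-line solitons just quoted start from \eqref{E:soliton}, or from a small perturbation of it. They leave open whether the equation has other permanent patterns of lines. For instance, one could imagine crests which oscillate, webs carrying trapped waves, or junctions not described by a Grassmannian. We prove that there are none.

\begin{definition}\label{D:loc}
Let $\ell_j=(1,b_j,d_j)\in\RR^3$, $1\le j\le n$, be distinct. We call the plane $\ell_j\cdot x=0$ {\bf supersonic} if $4d_j>3b_j^2$. A real solution $(u,v)$ of \eqref{E:KP} on $\RR^3$, smooth with bounded derivatives of all orders, is {\bf localized along} these planes if, for some $a,C>0$,
\be\label{E:loc}
|u(x)|+|v(x)|\le C\sum_{j=1}^ne^{-a|\ell_j\cdot x|},\qquad x\in\RR^3 .
\ee
\end{definition}

A plane in space-time is a line in uniform motion. It is supersonic when the line outruns all linear waves with parallel crests, as every line soliton does. Translating the planes only changes $C$.

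\begin{theorem}\label{T:main}
A solution of \eqref{E:KP} is localized along finitely many supersonic planes if and only if it is a $\mathrm{Gr}(N,M)_{\ge0}$ KP soliton. If the planes are $\ell_j\cdot x=0$, the parameters $\kappa_1,\dots,\kappa_M$ can be chosen in
\be\label{E:K}
\mathcal K=\Big\{\tfrac12\Big(b_j\pm\sqrt{4d_j-3b_j^2}\Big):\ 1\le j\le n\Big\}.
\ee
\end{theorem}

The planes need not be in general position, and nothing is assumed about the solution near them. Two special cases follow at once.

\begin{corollary}
\hfill
\begin{itemize}
\item[(1)] A nonzero solution localized along one supersonic plane is a line soliton.
\item[(2)] A travelling wave of \eqref{E:KP}, smooth with bounded derivatives, which decays exponentially away from finitely many rays moving at supersonic speeds is a $\mathrm{Gr}(N,M)_{\ge0}$ KP soliton.
\end{itemize}
\end{corollary}

Localization between the planes is essential. The function $\tau=e^{\theta(x,0)}+\int_1^2e^{\theta(x,k)}dk+e^{\theta(x,3)}$ gives a solution which decays exponentially on both sides of a region $|x_1|\le C(|x_2|+|x_3|)$ and is not of the form \eqref{E:soliton}. We do not know whether the supersonic condition can be dropped from the hypothesis.

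No scattering theory is available for the class \eqref{E:loc}, so we construct the eigenfunction of the Lax pair directly from the time evolution. The proof has four steps.
\begin{itemize}
\item[(1)] The formal eigenfunction converges near $\lambda=\infty$. The reason is the identity \eqref{E:kato}, in the spirit of Kato's smoothing effect \cite{K83}, which bounds each coefficient of the series by the preceding one.
\item[(2)] Positivity for the heat equation makes the logarithmic derivative of the eigenfunction a Herglotz function as far as we continue it. This rules out exponential growth in $x$. We use the determinants of Segal and Wilson \cite{SW85}. For KdV, the link between positive $\tau$-functions and Herglotz functions is due to Kotani \cite{Ko18}.
\item[(3)] A singularity of the eigenfunction produces a solution of the Lax pair of maximal growth. We propagate this growth across the planes, by the method of viscosity solutions (cf.\ \cite{ES89}), into a region where it is forbidden. Only finitely many real singularities survive.
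\item[(4)] The eigenfunction is then rational, the solution is a Wronskian, and positivity determines the signs of the minors.
\end{itemize}

Section \ref{S:pre} fixes notation and collects facts on solitons. Steps (1) and (2) are carried out in Sections \ref{S:eigen} and \ref{S:pos}, step (3) in Sections \ref{S:growth} and \ref{S:sing}, and step (4) in Section \ref{S:tau}.

\section{Notation, definitions, and preliminaries}\label{S:pre}

Fix a solution localized along supersonic planes. By interpolation, after decreasing $a$, all derivatives of $u,v$ satisfy \eqref{E:loc}. Write $\partial=\partial_{x_1}$, $\jx=(1+|x|^2)^{1/2}$, and
\[
\rho(x)=\max_j\ell_j\cdot x,\qquad \rho_-=\min(\rho,0),\qquad \mathcal C_-=\{\rho<0\},\qquad \mathcal C_+=-\mathcal C_- .
\]
Thus $\mathcal C_-$ lies to the left of all the planes and $\mathcal C_+$ to the right. The system \eqref{E:KP} is the compatibility condition of the Lax pair
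\be\label{E:Lax}
\partial_{x_2}\Phi=\partial^2\Phi+u\Phi,\qquad
\partial_{x_3}\Phi=\partial^3\Phi+\tfrac32u\,\partial\Phi+\tfrac34(\partial u+v)\Phi .
\ee
The {\bf adjoint pair} is obtained by changing the signs of $\partial_{x_2}$ and $v$. The {\bf free pair} is the case $u=v=0$. Our hypotheses are invariant under the reflection of $x_2$, which exchanges \eqref{E:Lax} with its adjoint, and under the reflection of $(x_1,x_3)$, which exchanges left with right. Results proved in one setting will be used in the reflected ones.

The first equation in \eqref{E:Lax} is parabolic, and the second expresses $x_3$-derivatives by $x_1$-derivatives. Hence every derivative of a solution at $x$ is bounded by its $L^2$ norm on the unit ball about $x$, uniformly in $x$. We refer to this, and to its inhomogeneous version, as the {\bf local estimates}.

Let $\Theta(\lambda)=(\lambda,\lambda^2,\lambda^3)$, so that $\theta(x,\lambda)=x\cdot\Theta(\lambda)$, and put
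\[
\mathcal S=\{\Re\Theta(\lambda):\lambda\in\CC\},\qquad L_\lambda=-(3|\lambda|^2,-3\Re\lambda,1).
\]

\begin{lemma}\label{L:geom}
\hfill
\begin{itemize}
\item[(a)] Every $\zeta\in\mathcal S-\mathcal S$ satisfies
\be\label{E:gap}
4\zeta_1\zeta_3-3\zeta_2^2\le\zeta_1^4 .
\ee
There are $c_0\in(0,a/4]$ and a neighbourhood $\mathcal N$ of $\conv\{\ell_j\}$ such that \eqref{E:gap} fails for $\zeta=r\beta$ whenever $\beta\in\mathcal N$ and $0<|r|\le2c_0$.
\item[(b)] Let $\zeta^0=\Re\Theta(\lambda_0)$. Then $L_{\lambda_0}\in\mathcal C_-$, and $(\zeta-\zeta^0)\cdot L_{\lambda_0}=o(|\zeta-\zeta^0|)$ as $\zeta\to\zeta^0$ in $\mathcal S$. If $\lambda_0\notin\mathcal K$, then $\zeta^0\notin\conv\Theta(\mathcal K)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\zeta=\Re(\Theta(\lambda)-\Theta(\mu))$, $\lambda-\mu=\zeta_1+i\delta\ne0$, and $\lambda^2-\mu^2=\zeta_2+i\eta$. Then
\[
4\zeta_1\zeta_3-3\zeta_2^2=\zeta_1^4-3\zeta_1^2\delta^2-3(\eta\zeta_1-\zeta_2\delta)^2/|\lambda-\mu|^2 .
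\]
The second claim holds because the concave function $4d-3b^2$ is positive on $\conv\{\ell_j\}$.

(b) One has $-\ell_j\cdot L_\lambda=3|\lambda-b_j/2|^2+d_j-\frac34b_j^2>0$, and
\[
\theta(L_{\lambda_0},\lambda_0+w)-\theta(L_{\lambda_0},\lambda_0)=-w^3-3i(\Im\lambda_0)w^2 .
\]
For small $w$, $|\Re\Theta(\lambda_0+w)-\zeta^0|$ is at least $c|w|$ if $\lambda_0\notin\RR$, and at least $c|w|^2$ if $\lambda_0\in\RR$. Finally $\zeta^0_2\le(\zeta_1^0)^2$, while $\zeta_2>\zeta_1^2$ on $\conv\Theta(\mathcal K)\setminus\Theta(\mathcal K)$.
\end{proof}

\begin{lemma}\label{L:soliton}
Let $(u,v)$ be given by \eqref{E:soliton}.
\begin{itemize}
\item[(a)] It is localized along finitely many supersonic planes. If it is localized along the planes $\ell_j\cdot x=0$, it has a representation \eqref{E:soliton} with all $\kappa_i\in\mathcal K$.
\item[(b)] If \eqref{E:Lax} has a solution $\Phi\not\equiv0$ with $|\Phi|\le e^{\zeta\cdot x}$, then $\zeta\in\mathcal S\cup\conv\{\Theta(\kappa_i)\}$.
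\end{itemize}
\end{lemma}

\begin{proof}
(a) The sets $I$ with $\Delta_I(A)>0$ are the bases of a matroid. When the weights $\theta_i=\theta(x,\kappa_i)$ are distinct, the greedy algorithm gives a unique basis of largest weight, and it beats every other basis by at least $\min_{i\ne j}|\theta_i-\theta_j|$. This gives \eqref{E:loc} for the planes $\theta_i=\theta_j$. For such a plane $b=\kappa_i+\kappa_j$ and $4d-3b^2=(\kappa_i-\kappa_j)^2$.

An index lying in no basis, or in every basis, can be removed without changing $(u,v)$. Any other index $j$ lies in the heaviest basis for $x$ near $(2\kappa_j,-1,0)$, where $\theta_j$ is the largest weight, and does not lie in it at $-x$. So $j$ is exchanged with some $i$ across an open sector of the plane $\theta_i=\theta_j$. Far out in this sector $u$ approaches a line soliton. The plane is therefore one of the given ones, and $\kappa_j\in\mathcal K$.

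(b) For the free pair, the Fourier transform of $e^{-\zeta\cdot x}\Phi$ is supported where $\zeta+i\xi\in\Theta(\CC)$, so $\zeta\in\mathcal S$. In general, let $P$ be the monic operator in $\partial$ of order $N$ annihilating the functions $\sum_jA_{ij}e^{\theta_j}$, and factor $\prod_j(\partial-\kappa_j)=QP$. Then $P$ intertwines the free pair with \eqref{E:Lax} \cite{D03}, and $Q$ does the reverse. Their coefficients have bounded derivatives, and converge to constants along almost every ray $\RR_+y$.

If $\zeta\notin\mathcal S$, the free solution $Q\Phi$ vanishes. Then $(\Phi,\partial\Phi,\dots,\partial^{M-N-1}\Phi)$ solves a linear system along the ray, whose matrix converges to one with eigenvalues among the $\theta(y,\kappa_j)$. Hence $\zeta\cdot y\ge\min_j\theta(y,\kappa_j)$ for almost every $y$, which means $\zeta\in\conv\{\Theta(\kappa_j)\}$.
\end{proof}

It remains to prove that a localized solution has the form \eqref{E:soliton}.

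\section{Existence of the eigenfunction}\label{S:eigen}

\begin{theorem}\label{T:eigen}
There are $R>0$, solutions $\Phi_\pm=e^{\theta}m_\pm$ of \eqref{E:Lax}, and solutions $\Phi_\pm^*=e^{-\theta}m_\pm^*$ of the adjoint pair with the following properties. The functions $m_\pm,m_\pm^*$ are holomorphic in $|\lambda|\ge R$, real for real $\lambda$, and equal to $1$ at $\infty$. Moreover,
\begin{gather}
|m_\pm-1|+|m_\pm^*-1|\le C\jx^2e^{\frac a2\rho_-(\mp x)},\label{E:poly}\\
m_-=T(\lambda)\,m_+,\qquad m_-^*=m_+^*/T(\lambda),\label{E:T}
\end{gather}
where $T$ is holomorphic and zero free in $|\lambda|\ge R$, $T(\infty)=1$. For real $|\lambda|\ge R$, all four functions lie between two positive constants on $\RR^3$.
\end{theorem}

\begin{proof}
\step{The formal series.} Put $m_-=\sum_{j\ge0}w_j\lambda^{-j}$, where
\[
w_0=1,\qquad w_{j+1}=\frac12\int_{-\infty}^{x_1}(\partial_{x_2}-\partial^2-u)w_j\,dx_1' .
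\]
By induction, $w_j$ and its derivatives are $O(\jx^{j-1}e^{a\rho_-})$ for $j\ge1$. The series $e^\theta m_-$ solves the first equation in \eqref{E:Lax}. By compatibility, so does its defect in the second equation. The leading coefficient of this defect would be independent of $x_1$ and vanish at $x_1=-\infty$, so the defect is zero. Thus $w=w_j$ and $\widetilde w=w_{j+1}$ satisfy
\begin{align*}
2\partial\widetilde w&=\partial_{x_2}w-\partial^2w-uw,\\
\partial_{x_3}w&=\partial^3w+\tfrac32(\partial^2+\partial_{x_2})\widetilde w+\tfrac32u\,\partial w+\tfrac34(\partial u+v)w .
\end{align*}
Multiply the second equation by $w$, and use the first to eliminate $\widetilde w\,\partial_{x_2}w$ and then $\widetilde w\,\partial w$. The result is
\be\label{E:kato}
\begin{split}
6\,\partial(\widetilde w^2)={}&(3\partial\partial_{x_2}-2\partial_{x_3}-\partial^3)(w^2)+6(\partial_{x_2}-\partial^2-u)(w\widetilde w)\\
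&-3\,\partial(uw^2)+3vw^2 .
\end{split}
\ee

\step{Convergence.} For $0<\epsilon\le a$ and $0<\delta\le\frac12$, let
\[
\phi=e^{-\epsilon\delta\jx}\Big(\sum_je^{\ell_j\cdot x}\Big)^{-\epsilon}\prod_j\Big(1+\frac1{1+e^{a\ell_j\cdot x}}\Big).
\]
Uniformly in $\epsilon$ and $\delta$, $-\partial\phi$ is comparable to $(\epsilon+\sum_je^{-a|\ell_j\cdot x|})\phi$. It therefore dominates $(|u|+|v|)\phi$ and all derivatives of $\phi$ of orders $1$ to $3$. Integrate \eqref{E:kato} against $\phi$. For $j\ge1$ all integrals converge, and
\[
\int|\partial\phi|\,\widetilde w^2\le C\int|\partial\phi|\,(w^2+|w\widetilde w|).
\]
Hence $\int|\partial\phi|w_j^2\le C^j\int|\partial\phi|w_1^2\le C^j(\epsilon\delta)^{-3}$. Choosing $(\epsilon,\delta)=(a/\jx,\frac12)$, and then $(a,1/(2\jx))$, we get
\[
|w_j|_{L^2(B(x,1))}\le C^j\jx^2e^{\frac a2\rho_-(x)} .
\]
So the series converges for large $|\lambda|$, and the local estimates give \eqref{E:poly}. The other three functions are obtained by reflection.

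\step{Proof of \eqref{E:T}.} Write $\Phi_\pm=\mathcal W_\pm e^\theta$ with formal pseudodifferential operators $\mathcal W_\pm=1+\sum_jw_j^\pm\partial^{-j}$. Then $S=\mathcal W_+^{-1}\mathcal W_-=\sum_js_j\partial^{-j}$ commutes with the free pair. In particular $2\partial s_{j+1}=(\partial_{x_2}-\partial^2)s_j$, so each $s_j$ is a polynomial in $x_1$. Since $s_j-w_j^-\to0$ as $x_1\to+\infty$, its degree is at most $2$ by \eqref{E:poly}. The same holds for $S^{-1}$. Degrees in $x_1$ add under composition, so $S$ is independent of $x_1$. By the free pair it has constant coefficients, say $S=T(\partial)$.

This gives $m_-=Tm_+$, and $T=\lim_{x_1\to+\infty}m_-$ is holomorphic. The formal adjoint eigenfunctions $(\mathcal W_\pm^*)^{-1}e^{-\theta}$ have the normalization of $\Phi_\pm^*$, so
\be\label{E:dual}
\Phi^*_\pm=(\mathcal W_\pm^*)^{-1}e^{-\theta}.
\ee
The second identity in \eqref{E:T} follows.

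\step{Real $\lambda$.} Let $\lambda$ be large and negative, and $\Gamma_s=(x_1+2\lambda s+\sqrt2B_s,\,x_2-s,\,x_3)$, with $B$ a Brownian motion. By the Feynman-Kac formula,
\[
m_-(x)=\mathbb E\big[e^{\int_0^su(\Gamma_{s'})ds'}m_-(\Gamma_s)\big].
\]
By \eqref{E:loc}, $\sup_x\mathbb E\int_0^\infty|u(\Gamma_s)|ds\le C/|\lambda|$. Khas'minskii's lemma then gives $\mathbb E\exp(2\int_0^\infty|u(\Gamma_s)|ds)\le2$. The path drifts into $\mathcal C_-$, so $m_-(\Gamma_s)\to1$ in $L^2$ by \eqref{E:poly}. Thus $m_-=\mathbb E\exp\int_0^\infty u(\Gamma_s)ds$ lies between positive constants. For large positive $\lambda$ the same argument applies to $m_+$. Now use \eqref{E:T} and the reflections, and enlarge $R$.
\end{proof}

\section{Positivity of the eigenfunction}\label{S:pos}

From now on, a {\bf domain} is a connected open subset $\mathcal U$ of the Riemann sphere which contains $\{|\lambda|>R\}$ and is symmetric under conjugation. Its complement is denoted by $K$. Integrals $\oint$ are taken over cycles in $\mathcal U$ going once around $K$.

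In this section we assume that $m_-,m_-^*$ extend holomorphically to a domain $\mathcal U$ and satisfy, locally uniformly there,
\be\label{E:adm}
|m_--1|+|m_-^*-1|\le Ce^{\epsilon_0|x|+c_0\rho_-(x)} .
\ee
The small constant $\epsilon_0>0$ is fixed in the next proof and depends only on $c_0$ and the planes. By \eqref{E:poly}, $\{|\lambda|>R\}$ is such a domain.

For $\Phi=\Phi_-(x,\lambda)$ and $\Phi^*=\Phi_-^*(x,\mu)$, the following form is closed:
\[
\omega=\Phi\Phi^*dx_1+(\Phi^*\partial\Phi-\Phi\partial\Phi^*)dx_2+(\Phi^*\partial^2\Phi-\partial\Phi\,\partial\Phi^*+\Phi\partial^2\Phi^*+\tfrac32u\Phi\Phi^*)dx_3 .
\]

\begin{lemma}\label{L:Omega}
The form $\omega$ has a primitive
\[
\Omega(x;\lambda,\mu)=e^{\theta(x,\lambda)-\theta(x,\mu)}\Big(\frac1{\lambda-\mu}+\widehat\Omega(x;\lambda,\mu)\Big),
\]
where $\widehat\Omega$ is holomorphic on $\mathcal U\times\mathcal U$ and vanishes if $\lambda$ or $\mu$ is $\infty$. Moreover,
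\be\label{E:bilinear}
\oint\Phi_\pm(x,\lambda)\Phi_\pm^*(x',\lambda)\,d\lambda=0\qquad\text{for all }x,x' .
\ee
\end{lemma}

\begin{proof}
Let $\mathcal E=e^{\theta(x,\lambda)-\theta(x,\mu)}$, so that $|\mathcal E|=e^{\zeta\cdot x}$ with $\zeta\in\mathcal S-\mathcal S$. Subtracting its free value from $\omega$ leaves a closed form $\mathcal E\varpi$ with $\varpi=O(e^{2\epsilon_0|x|+c_0\rho_-})$. We look for a primitive $\mathcal E\widehat\Omega$ of this form.

If $|\zeta|>c_0/4$, integrate from infinity along the ray of direction $-\zeta$. This gives the only primitive with $\widehat\Omega=O(e^{2\epsilon_0|x|})$. If $|\zeta|<c_0/2$, integrate from $x_1=-\infty$. This gives a primitive with the same bound in $\mathcal C_-$. Both depend holomorphically on $(\lambda,\mu)$, and on the overlap the two values of $\widehat\Omega$ differ by a multiple of $1/\mathcal E$. There $-\zeta$ is not in the cone spanned by the $\ell_j$, by Lemma \ref{L:geom}(a). By compactness there is a unit vector $y\in\overline{\mathcal C_-}$ with $\zeta\cdot y\le-c_1$, for a fixed $c_1>0$. If $2\epsilon_0<\min(c_1,c_0/4)$, growth along $\RR_+y$ shows that the multiple is zero.

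As $\lambda\to\infty$, $|\zeta|\ge c|\lambda|^2$ and $\varpi=O(|\lambda|^2)$, so $\widehat\Omega$ and $\partial\widehat\Omega$ stay bounded. The equation
\be\label{E:Omega-x}
(\partial+\lambda-\mu)\widehat\Omega=m_-(\lambda)m_-^*(\mu)-1
\ee
then gives $\widehat\Omega=O(1/\lambda)$. The same holds in $\mu$, and Hartogs' theorem finishes the first claim.

By \eqref{E:Omega-x}, $m_--1=-\lim_{\mu\to\infty}\mu\widehat\Omega$ and $m_-^*-1=\lim_{\lambda\to\infty}\lambda\widehat\Omega$. Recursively, $u$ and the $x_1$-derivatives of $m_-,m_-^*$ are polynomial expressions in $\widehat\Omega$. Project $d\Omega=\omega$ on the negative powers of $\lambda$ and $\mu$. Along each line in $\RR^3$ we obtain a polynomial differential equation for $\widehat\Omega$ in the Banach space of bounded holomorphic functions on $\{|\lambda|,|\mu|>2R\}$. So $\Phi_-$ is real analytic along lines. By \eqref{E:dual}, the integral in \eqref{E:bilinear} and all its $x_1$-derivatives vanish at $x=x'$ (the formal bilinear identity \cite{D03}). By \eqref{E:Lax} so do all its derivatives. This proves \eqref{E:bilinear} for the sign $-$, and \eqref{E:T} gives the sign $+$.
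\end{proof}

In the next lemma $x_3$ is fixed, and $f\asymp g$ means that $f/g$ lies between two positive constants on $\RR^2$.

\begin{lemma}\label{L:minors}
For distinct reals $z_1,\dots,z_k,z_1',\dots,z_k'>2R$,
\be\label{E:minors}
\frac{\det\big[(z_i-z_j')^{-1}+\widehat\Omega(x;z_i,z_j')\big]}{\det\big[(z_i-z_j')^{-1}\big]}>0 .
\ee
\end{lemma}

\begin{proof}
\step{A monotonicity principle.} Suppose $\partial_{x_2}r=\partial^2r+q\,\partial r$, where $q$ and its derivatives are bounded. Suppose also $r\asymp r^0=\pm e^{\alpha x_1+\alpha'x_2}$ with $\alpha\neq0$. We claim that $\partial r\asymp\partial r^0$.

We may assume $r>0$ and $\alpha>0$. Suppose $r(x_1',x_2^0)>c>r(x_1'',x_2^0)$ with $x_1'<x_1''$. There is a strip such that $r>c$ on its right and $r<c$ on its left. In the half plane $x_2\le x_2^0$, consider the components of $\{r>c\}$ and $\{r<c\}$ containing the two points. They cannot cross, so one of them stays in the strip. On it, $r-c$ is a bounded ancient solution which vanishes on the lateral boundary. Such a solution is zero in a strip of bounded width, a contradiction. Hence $\partial r\ge0$. Since $\int_{x_1}^{x_1+l}\partial r\asymp r$ for large $l$, Harnack's inequality for $\partial r$ gives the lower bound. The upper bound is an interior estimate.

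\step{Gaussian elimination.} Write $\Phi_i=\Phi_-(z_i)$, $\Phi^*_j=\Phi^*_-(z_j')$, $\Omega_{ij}=\Omega(z_i,z_j')$. For $|\lambda|,|\mu|>R$ the constant $\epsilon_0$ can be taken arbitrarily small, so the first construction in Lemma \ref{L:Omega} applies whenever $\zeta\ne0$. Thus $\Omega_{ij}$ is the integral of $\Phi_i\Phi_j^*$ in $x_1$ from the end where it decays. By Theorem \ref{T:eigen}, each of $\Phi_i,\Phi_j^*,\Omega_{ij}$ is $\asymp$ its value for the free pair.

The binary Darboux transformation \cite{MS91}
\[
\widetilde\Phi_i=\Phi_i-\frac{\Omega_{i1}}{\Omega_{11}}\Phi_1,\qquad
\widetilde\Phi^*_j=\Phi^*_j-\frac{\Omega_{1j}}{\Omega_{11}}\Phi^*_1,\qquad
\widetilde\Omega_{ij}=\Omega_{ij}-\frac{\Omega_{i1}\Omega_{1j}}{\Omega_{11}}
\]
gives the same kind of objects for the heat equation with potential $u+2\partial^2\ln|\Omega_{11}|$. This potential has bounded derivatives. For $i>1$, the ratio $r=\Omega_{i1}/\Omega_{11}$ satisfies the hypotheses of the claim with $q=2\partial\ln|\Omega_{11}/\Phi_1^*|$, and $\widetilde\Phi_i=\Omega_{11}\partial r/\Phi_1^*$. So $\widetilde\Phi_i$ is $\asymp$ its free value. The same holds for $\widetilde\Phi_j^*$ by reflection, and for $\widetilde\Omega_{ij}$ by integration. By induction, every pivot in the elimination of $(\Omega_{ij})$ has the sign it has in the free case.
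\end{proof}

\begin{proposition}\label{P:herglotz}
On $\mathcal U\cap\{\Im\lambda>0\}$, $m_-$ has no zeros, $H=\partial\Phi_-/\Phi_-$ has positive imaginary part, and
\be\label{E:subexp}
\big|\ln|m_-|\big|+\big|\ln\Im H\big|=o(|x|)\qquad\text{locally uniformly in }\lambda .
\ee
\end{proposition}

\begin{proof}
Fix $\lambda_1\in\mathcal U\setminus\RR$. Let $G\subset\{|\lambda|<2R\}$ be a symmetric compact neighbourhood of $K$ with smooth boundary and connected complement, such that $\lambda_1\notin G$. For $h$ holomorphic and zero free near $G$, let $\mathfrak T_x(h)$ be the Fredholm determinant on $L^2(\partial G,d\nu/2\pi i)$ of the identity plus the kernel
\[
(\lambda,\nu)\mapsto\frac1{2\pi i}\int_{\partial G}\widehat\Omega(x;\lambda,\mu)\,\frac{h(\mu)/h(\nu)-1}{\mu-\nu}\,d\mu .
\]
It depends continuously on $h$. For $h=\prod_i(z_i-\lambda)/(z_i'-\lambda)$ with distinct nodes outside $G$,
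\[
\frac{h(\mu)/h(\nu)-1}{\mu-\nu}=\sum_{i,j}\frac{c_{ji}}{(\mu-z_j')(\nu-z_i)} .
\]
Setting $\mu=z_l$ shows that $(c_{ji})$ is the inverse of the matrix $((z_i-z_j')^{-1})$. By residues, $\mathfrak T_x(h)$ is then the left side of \eqref{E:minors}.

The real span of the functions $(z-\lambda)^{-1}$, $z>2R$, is dense among the holomorphic functions $f$ near $G$ with $f(\bar\lambda)=\overline{f(\lambda)}$, by Runge's theorem. Also $\ln\frac{z+\delta-\lambda}{z-\lambda}=\frac\delta{z-\lambda}+O(\delta^2)$. Hence
\be\label{E:dense}
\text{each such $e^f$ is a limit of products $h$ with distinct real nodes $>2R$.}
\ee
By Lemma \ref{L:minors}, $\mathfrak T_x(e^f)\ge0$. This applies to the product with $z_1=\bar\lambda_1$, $z_2=\lambda_1$, and real $z_1',z_2'>2R$. Let $z_1',z_2'\to\infty$ and expand $\widehat\Omega$ by \eqref{E:Omega-x}. We obtain
\[
\Im\big(\overline{m_-}\,(\partial+\lambda_1)m_-\big)\big/\Im\lambda_1\ge0\qquad\text{at }\lambda=\lambda_1 .
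\]

The set $\mathcal U\cap\{\Im\lambda>0\}$ is connected, and on it the meromorphic function $H$ has $\Im H\ge0$. So $H$ is holomorphic and $\Im H>0$ there. The zeros of $m_-$ are therefore independent of $x_1$, and there are none because $m_-\to1$ as $x_1\to-\infty$.

The functions $|x|^{-1}\ln|m_-(x,\cdot)|$ are subharmonic on $\mathcal U$, locally bounded above, and zero at $\infty$. By \eqref{E:poly}, every $L^1_{loc}$ limit as $|x|\to\infty$ is $\le0$ near $\infty$, hence zero near $\infty$. Off the real axis the limit is harmonic, so it vanishes, and the convergence is locally uniform. Finally, $|H-\lambda|\le1$ for $|\lambda|\ge C\jx^2$. Harnack's inequality in $\lambda$ then gives $|\ln\Im H|\le C\ln(2+|x|)$.
\end{proof}

\section{Growth estimates for the Lax pair}\label{S:growth}

\begin{definition}
A domain $\mathcal U$ is {\bf regular} if $m_-$, $m_-^*$, $T$, $1/T$ extend holomorphically to it, with $|m_-|+|m_-^*|\le e^{o(|x|)}$ locally uniformly as $|x|\to\infty$.
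\end{definition}

By \eqref{E:T}, the same then holds for $m_+$ and $m_+^*$. Given solutions $\varphi_\nu$ of \eqref{E:Lax} and $r_\nu\to\infty$, define the upper semicontinuous function
\be\label{E:V}
V(y)=\limsup_{\nu\to\infty,\ y'\to y}r_\nu^{-1}\ln|\varphi_\nu(r_\nu y')| .
\ee

\begin{lemma}\label{L:touch}
Suppose $\beta\in C^1$ and $V-\beta$ has a finite local maximum at $y^*$. Then there is a solution of \eqref{E:KP}, localized along those of the planes which contain $y^*$, whose Lax pair has a solution $\varphi\not\equiv0$ with $|\varphi|\le e^{\nabla\beta(y^*)\cdot x}$.
\end{lemma}

\begin{proof}
Adding $|y-y^*|^2$ to $\beta$ makes the maximum strict. Along a subsequence, $r_\nu^{-1}\ln|\varphi_\nu(r_\nu y)|-\beta(y)$ attains its maximum over a fixed ball at points $y^\nu\to y^*$, and the maxima converge to $V(y^*)-\beta(y^*)$. The functions $\varphi_\nu(r_\nu y^\nu+x)/\varphi_\nu(r_\nu y^\nu)$ equal $1$ at $x=0$ and are bounded by $e^{\nabla\beta(y^*)\cdot x+o(1)}$ on compact sets. By the local estimates they converge smoothly along a further subsequence, together with the translates of $(u,v)$. Planes not containing $y^*$ recede to infinity.
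\end{proof}

The next lemma says that the decay rate in $\mathcal C_-$ does not deteriorate as $\lambda$ approaches $K$.

\begin{lemma}\label{L:rate}
On a regular domain, $|m_--1|\le e^{2c_0\rho_-(x)+o(|x|)}$ locally uniformly in $\lambda$. In particular \eqref{E:adm} holds.
\end{lemma}

\begin{proof}
Fix $\lambda\in\mathcal U$. Let $W(y)$ be the upper limit of $r^{-1}\ln|m_-(ry',\lambda')-1|$ as $r\to\infty$, $y'\to y$, $\lambda'\to\lambda$. It is homogeneous of degree one and $W\le0$. By \eqref{E:poly} and the two constants theorem in $\lambda$, $W<0$ on $\mathcal C_-$.

Let $\rho_B$ be the support function of a strictly convex body $B\subset\mathcal N$ containing the $\ell_j$ in its interior. Away from the origin, $\rho_B$ is $C^1$, $\nabla\rho_B\in\mathcal N$, and $\rho_B>\rho$. Let $c$ be the largest number $\le2c_0$ such that $W\le c\rho_B$ on $\{\rho_B\le0\}$. Then $c>0$. If $c<2c_0$, equality holds at some $y^*$ with $\rho_B(y^*)<0$.

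Now $\Phi_--e^\theta$ solves \eqref{E:Lax} up to a source of size $e^{a\rho}|e^\theta|$. Since $a\rho(y^*)<c\rho_B(y^*)=W(y^*)$, this source disappears in the limit taken in the proof of Lemma \ref{L:touch}. We get a nonzero free solution bounded by $e^{\zeta\cdot x}$, where $\zeta=\Re\Theta(\lambda)+c\nabla\rho_B(y^*)$. By Lemma \ref{L:soliton}(b), $c\nabla\rho_B(y^*)\in\mathcal S-\mathcal S$, contradicting Lemma \ref{L:geom}(a). Hence $c=2c_0$, and we let $B$ shrink to $\conv\{\ell_j\}$.
\end{proof}

Next comes a maximum principle on the planes $x_3=\mathrm{const}$. It uses $\Phi_-$ as a generating pair, as in the theory of pseudoanalytic functions.

\begin{lemma}\label{L:max}
Let $\mathcal U$ be regular, $\lambda_1\in\mathcal U\setminus\RR$, and $\zeta^1=\Re\Theta(\lambda_1)$. Suppose the $\varphi_\nu$ are real and $|\varphi_\nu(x^\nu)|\ge e^{-o(r_\nu)}$ at some points $x^\nu=o(r_\nu)$. Then $V(y)\ge\zeta^1\cdot y$ for some $y$ with $y_3=0$, $|y|=1$.
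\end{lemma}

\begin{proof}
Write $\Phi_-(\lambda_1)=\Phi_1+i\Phi_2$. By Proposition \ref{P:herglotz}, the Wronskian $J=\Phi_1\partial\Phi_2-\Phi_2\partial\Phi_1$ has no zeros. For a real solution $\varphi$, define $\alpha=(\alpha_1,\alpha_2)$ by
\[
\varphi=\alpha_1\Phi_1+\alpha_2\Phi_2,\qquad \partial\varphi=\alpha_1\partial\Phi_1+\alpha_2\partial\Phi_2 ,
\]
and put $\Xi=\partial^2\varphi-\alpha_1\partial^2\Phi_1-\alpha_2\partial^2\Phi_2$. Differentiation and the heat equation give
\[
\partial\alpha=\frac\Xi J(-\Phi_2,\Phi_1),\qquad \Phi_1\partial_{x_2}\alpha_1+\Phi_2\partial_{x_2}\alpha_2=\Xi .
\]
So the Jacobian of $\alpha$ in $(x_1,x_2)$ is $-\Xi^2/J$, which does not change sign.

On a disk in a plane $x_3=\mathrm{const}$, $\alpha$ has degree zero over every value whose modulus exceeds the maximum of $|\alpha|$ on the boundary. Hence $\Xi=0$ on the open set where $|\alpha|$ exceeds that maximum. The formulas above show that $\alpha$ is locally constant on this set, so the set is empty. Thus $|\alpha|$ obeys the maximum principle.

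Apply this to $\varphi_\nu$ on the disk of radius $r_\nu$ about the $x_3$-axis in the plane $x_3=x_3^\nu$. By \eqref{E:subexp}, $|\alpha(x^\nu)|\ge e^{-o(r_\nu)}$. If $V<\zeta^1\cdot y$ on the unit circle, then \eqref{E:subexp} and the local estimates give $|\alpha|\le e^{-cr_\nu}$ on the boundary, a contradiction.
\end{proof}

Let $\Lambda$ be the intersection of all the planes. We distinguish three types of arrangements:
\begin{itemize}
\item[I.] All $b_j$ are equal. This includes the case $n=1$.
\item[II.] The $b_j$ are not all equal and $\Lambda$ is a line. Then $\Lambda=\RR\mathbf e$ with $\mathbf e_3=1$.
\item[III.] $\Lambda=\{0\}$.
\end{itemize}
Theorem \ref{T:main} is proved for the three types in this order. In types II and III, the planes through a point outside $\Lambda$ form an arrangement of an earlier type, or there are none. We may therefore assume the theorem for them.

\begin{lemma}\label{L:prop}
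Consider type II or III. Let $\lambda_0\notin\mathcal K$, $\zeta^0=\Re\Theta(\lambda_0)$, and $L=L_{\lambda_0}$. Suppose $V(y)\le\zeta^0\cdot y$ for all $y$, with strict inequality in $\mathcal C_-$. Then the inequality is strict at every $y^0$ such that the half line $y^0+\RR_+L$ misses $\Lambda$.
\end{lemma}

\begin{proof}
Write $y=y^0+\sigma L+z$ with $z\perp L$. Since $L\in\mathcal C_-$, there are $\sigma_1,\delta>0$ such that the tube $-\delta\le\sigma\le\sigma_1$, $|z|\le\delta$ misses $\Lambda$ and its end $\sigma=\sigma_1$ lies in $\mathcal C_-$. Put
\[
\beta=(\sigma+\delta)^{-1}+2\delta^{-3}|z|^2 .
\]
Suppose $V(y^0)=\zeta^0\cdot y^0$. For small $\epsilon>0$, the function $V-\zeta^0\cdot y-\epsilon\beta$ equals $-\epsilon/\delta$ at $y^0$ and is smaller near the boundary of the tube. So it has an interior maximum $y^*$, and $\beta(y^*)\le1/\delta$. Consequently $|\nabla\beta(y^*)|\le C$ and $L\cdot\nabla\beta(y^*)\le-(\sigma_1+\delta)^{-2}$, uniformly in $\epsilon$.

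The limit solution in Lemma \ref{L:touch} is a soliton with parameters in $\mathcal K$, by the induction hypothesis. Lemma \ref{L:soliton}(b) gives $\zeta^0+\epsilon\nabla\beta(y^*)\in\mathcal S\cup\conv\Theta(\mathcal K)$. For small $\epsilon$ this contradicts Lemma \ref{L:geom}(b).
\end{proof}

\section{The singular set of the eigenfunction}\label{S:sing}

\subsection{Continuation past an exposed point}

Let $\mathcal U$ be regular, $x^0\in\RR^3$, and
\[
g(\lambda)=\theta(x^0,\lambda)-\max_K\Re\theta(x^0,\cdot).
\]
Assume that $\Re g$ vanishes on $K$ only at $\lambda_0$ and $\bar\lambda_0$, which may coincide. We say that one of the functions $m_\pm,m^*_\pm$ {\bf continues} if, for some $c>0$, it extends holomorphically from $\{\Re g>0\}$ to $\{\Re g>-c\}$ with a locally uniform bound $Ce^{C|x|}$.

\begin{proposition}\label{P:continue}
\hfill
\begin{itemize}
\item[(a)] In type I, suppose $x^0\in\mathcal C_+\cup\mathcal C_-$. Then one of the pairs $(m_-,m_+^*)$, $(m_+,m_-^*)$ continues.
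\item[(b)] In types II and III, suppose $x^0=(2k,-1,0)$, $\Re(\lambda_0-k)^2\le0$, and $\lambda_0\notin\mathcal K$. Then one of the two pairs continues. Both continue, except possibly in type II when $x^0$ is parallel to $\mathbf e+L_{\lambda_0}$.
\end{itemize}
\end{proposition}

\begin{proof}
\step{A criterion.} Let $\Phi$ be one of $\Phi_\pm,\Phi_\pm^*$, and consider the real functions
\[
\varphi_s(x)=\frac1{2\pi i}\oint e^{sg(\mu)}\mu^p\,\Phi(x,\mu)\,d\mu,\qquad s\ge0,\quad p=0,1,2 .
\]
They solve the same pair as $\Phi$. We claim that continuation follows if, for some $c>0$,
\be\label{E:crit}
|\varphi_s(x)|\le e^{-cs}\qquad\text{whenever }s\ge1/c,\ |x|\le cs .
\ee
Indeed, \eqref{E:crit} and the trivial bound $Ce^{C(s+|x|)}$ give $|\varphi_s(x)|\le Ce^{-cs+C|x|}$ for all $s$ and $x$. Up to an entire function of size $e^{C|x|}$, $\Phi$ equals $\frac1{2\pi i}\oint\Phi(x,\mu)(\lambda-\mu)^{-1}d\mu$. For $\Re g(\lambda)>0$ and a cycle close to $K$, insert
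\[
\frac1{\lambda-\mu}=\frac{g(\lambda)-g(\mu)}{\lambda-\mu}\int_0^\infty e^{-sg(\lambda)}e^{sg(\mu)}\,ds .
\]
The quotient is a polynomial of degree at most $2$ in $\mu$. So we obtain Laplace transforms of the $\varphi_s$, and they converge for $\Re g(\lambda)>-c$. This is P\'olya's classical argument.

\step{Proof of (a).} Say $x^0\in\mathcal C_+$. Differentiate \eqref{E:bilinear} $p$ times in $x_1'$ and set $x'=-sx^0\in\mathcal C_-$. This gives
\[
\oint e^{sg}\,\Phi_-(x,\mu)\,(\partial-\mu)^pm_-^*(-sx^0,\mu)\,d\mu=0 .
\]
By Lemma \ref{L:rate}, $(\partial-\mu)^pm_-^*=(-\mu)^p+O(e^{-c's})$, where $c'>0$ does not depend on the cycle. Choose a cycle on which $\Re g\le c'/2$. Then \eqref{E:crit} follows for $\Phi_-$. Pairing $\Phi_+^*$ with $\Phi_+(sx^0)$ in the same way gives \eqref{E:crit} for $\Phi_+^*$. If $x^0\in\mathcal C_-$, we obtain the other pair.

\step{Proof of (b).} Suppose \eqref{E:crit} fails for $\Phi_-$ and some $p$. Then there are $s_\nu\to\infty$ and $x^\nu=o(s_\nu)$ with $|\varphi_{s_\nu}(x^\nu)|\ge e^{-o(s_\nu)}$. In the integral defining $\varphi_s$ we may replace $m_-$ by $m_--1$. Lemma \ref{L:rate}, on cycles close to $K$, gives for every $\delta>0$
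\[
|\varphi_s(x)|\le C_\delta\exp\Big(\max_K\Re\big(sg+\theta(x,\cdot)\big)+2c_0\rho_-(x)+\delta(s+|x|)\Big).
\]
Let $\zeta^0=\Re\Theta(\lambda_0)$. Since $\Re g$ is maximal on $K$ only at $\lambda_0,\bar\lambda_0$, the maximum above equals $\zeta^0\cdot x+o(|x|)$ as $|x|/s\to0$. Choose $r_\nu\to\infty$ with $r_\nu/s_\nu\to0$ slowly enough. Then $x^\nu=o(r_\nu)$, $|\varphi_{s_\nu}(x^\nu)|\ge e^{-o(r_\nu)}$, and the function \eqref{E:V} for the sequence $\varphi_{s_\nu}$ satisfies
\[
V(y)\le\zeta^0\cdot y+2c_0\rho_-(y).
\]

Apply Lemma \ref{L:prop} on the unit circle of the plane $y_3=0$. In type III it gives $V<\zeta^0\cdot y$ on the whole circle. In type II there is one possible exception, the unit vector $y^\sharp$ in the direction of $-(\mathbf e+L_{\lambda_0})$.

Unless $y^\sharp$ is a positive multiple of $-x^0$, there is $\xi\in\RR^2\times\{0\}$ with $\xi\cdot x^0>0$ and, in type II, $\xi\cdot y^\sharp>0$. For small $\epsilon>0$ we then have $V<(\zeta^0+\epsilon\xi)\cdot y$ on the whole circle. Let $(\eta_1,\eta_2)$ be the first two components of $\zeta^0+\epsilon\xi$. Then
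\[
2k\eta_1-\eta_2>\Re(2k\lambda_0-\lambda_0^2)\ge k^2,
\]
so $\eta_2<\eta_1^2$. Thus $(\eta_1,\eta_2)=(\Re\lambda_1,\Re\lambda_1^2)$ for some $\lambda_1\notin\RR$. Also $\Re g(\lambda_1)>0$, so $\lambda_1\in\mathcal U$. This contradicts Lemma \ref{L:max}.

Hence $m_-$ continues, unless we are in type II and $y^\sharp\in-\RR_+x^0$. For $m_+$ the same argument applies with $-y^\sharp$ in place of $y^\sharp$. For the adjoint functions all exponents change sign, which replaces $x^0$ by $-x^0$ in the exceptional condition. So $(m_-,m_+^*)$ continues unless $y^\sharp\in-\RR_+x^0$, and $(m_+,m_-^*)$ continues unless $y^\sharp\in\RR_+x^0$.
\end{proof}

We record a consequence of the two constants theorem. Suppose $F(x,\cdot)$ is holomorphic on a disk about $\lambda_0$ with $|F|\le Ce^{C|x|}$. Suppose $|F|\le e^{\gamma(x)+o(|x|)}$ locally uniformly on a sector with vertex $\lambda_0$, where $|\gamma(x)|\le C|x|$. Then for every $\epsilon>0$,
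\be\label{E:TC}
|F(x,\lambda)|\le C_\epsilon e^{\gamma(x)+\epsilon|x|}\qquad\text{on some smaller disk about }\lambda_0 .
\ee
The set $\{\Re g>0\}$ contains such a sector. Apply \eqref{E:TC} to $\partial m_-=T\partial m_+$ as $x_1\to+\infty$, using Lemma \ref{L:rate} for $m_+$. We find that
\be\label{E:Text}
\text{if $m_-$ continues, then $T=\lim_{x_1\to+\infty}m_-$ is holomorphic near $\lambda_0$.}
\ee
Likewise $1/T$ is holomorphic near $\lambda_0$ if $m_+$ continues.

\subsection{Finiteness of the singular set}

\begin{theorem}\label{T:finite}
There is a finite set $K\subset\RR$ whose complement is a regular domain.
\end{theorem}

\begin{proof}
\step{There are no singularities off the real axis.} For $k\in\RR$ and $\eta>0$, let
\[
\mathcal U_{k,\eta}=\{|\lambda|>R\}\cup\{\Re(\lambda-k)^2<-\eta\}.
\]
The second set consists of two unbounded convex regions, one in each half plane. So any two of these domains have a connected intersection, and the union $\mathcal U$ of the regular ones is regular. Suppose its complement $K$ is not contained in $\RR$. Then
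\[
\eta(k)=\max_{\lambda\in K}\big(-\Re(\lambda-k)^2\big)
\]
is positive on an interval. The function $\eta(k)+k^2$ is convex. Where it is differentiable, the maximum is attained only at one pair $\lambda_0,\bar\lambda_0\notin\RR$. Choose such a $k\neq b_1/2$ in the interval, and put $x^0=(2k,-1,0)$. In type I, $x^0\in\mathcal C_+\cup\mathcal C_-$.

By Proposition \ref{P:continue} and reflection, we may assume that $m_-$ and $m_+^*$ continue. For small $c$, $\{\Re g>-c\}$ is again a pair of unbounded convex regions, so the continuations agree with the given functions on $\mathcal U$. By \eqref{E:Text}, $T$ is holomorphic on a disk $D$ about $\lambda_0$. We may assume that it has no zeros in $D\setminus\{\lambda_0\}$. Apply \eqref{E:TC} to $m_--1$ and to $m_+^*-T=T(m_-^*-1)$, using Lemma \ref{L:rate}. After shrinking $D$, \eqref{E:adm} holds on the domain obtained by adding $D\setminus\{\lambda_0\}$ and its mirror image to $\mathcal U$.

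Proposition \ref{P:herglotz} now shows that $m_-$ has no zeros in $D\setminus\{\lambda_0\}$, and that $m_-,m_-^*$ grow subexponentially there. Since $m_-\to1$ on $D$ as $x_1\to-\infty$, the argument principle excludes a zero at $\lambda_0$. By Hurwitz's theorem $T(\lambda_0)\ne0$. So $m_-^*$ is holomorphic on $D$, and the growth bounds extend to $\lambda_0$ by the maximum principle. Hence $\mathcal U_{k,\eta}$ is regular for $\eta$ slightly smaller than $\eta(k)$. This domain contains $\lambda_0$, a contradiction.

\step{The real singularities are finite in number.} Now let $\mathcal U$ be the largest regular domain containing $\CC\setminus\RR$, and let $k\in K\subset\RR$. With $x^0=(2k,-1,0)$ we have $g=-(\lambda-k)^2$ and $\lambda_0=k$. By \eqref{E:TC}, a function which continues grows subexponentially at the real points near $k$ as well.

In types II and III, $x^0$ and $L_k$ are both orthogonal to $\Theta'(k)$. So the exceptional case of Proposition \ref{P:continue}(b) requires $\mathbf e\cdot\Theta'(k)=0$, which holds for at most two values of $k$. If $k$ is not one of these and $k\notin\mathcal K$, both pairs continue. Then $T$ and $1/T$ are holomorphic near $k$, contradicting $k\in K$. Hence $K$ is finite.

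In type I, $x^0\in\mathcal C_+\cup\mathcal C_-$ unless $k=b_1/2$. In that case replace $x^0$ by $x^0+\epsilon L_k\in\mathcal C_-$. For small $\epsilon$, the new function $g=-(\lambda-k)^2-\epsilon(\lambda-k)^3$ still vanishes on $K$ only at $k$. So one pair always continues, and $T$ or $1/T$ is holomorphic near $k$. By \eqref{E:T}, $k$ is isolated in $K$. Since $K$ is compact, it is finite.
\end{proof}

\section{Reconstruction of the $\tau$-function}\label{S:tau}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $K$ be the finite set of Theorem \ref{T:finite}.

\step{The eigenfunctions are rational.} By Proposition \ref{P:herglotz}, $H$ is a Herglotz function. It is real and holomorphic on $\RR\setminus(-R,R)$, and $H=\lambda-u/(2\lambda)+\cdots$ at infinity. So
\[
H=\lambda+\int\frac{d\sigma_x(k)}{k-\lambda},
\]
where $\sigma_x$ is a positive measure on $[-R,R]$ of mass $u(x)/2$. Integrating in $x_1$,
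\[
\ln m_-=\int\frac{d\xi_x(k)}{k-\lambda},\qquad\ln T=\int\frac{d\xi(k)}{k-\lambda},\qquad 0\le\xi_x\le\xi=\int_\RR\sigma_x\,dx_1 .
\]

The heat equation gives $\partial_{x_2}H=\partial(\partial H+H^2+u)$. Put $\lambda=k+i\delta$, multiply by $\delta^2$, and let $\delta\to0$. We find $\partial\big(\sigma_x(\{k\})^2\big)=0$ in the sense of distributions. Since $u\to0$ as $x_1\to-\infty$, $\sigma_x(\{k\})=0$ for almost every $x$. Hence $\xi$ has no atoms. As $T$ is real and zero free on $\RR\setminus K$, $\xi$ has a locally constant density there. So $\xi$ has a bounded density, and $|m_-|\le C|\Im\lambda|^{-C}$ near $K$, uniformly in $x$. The singularities of $m_-$ are therefore poles of bounded order. The same holds for $m_-^*$.

\step{The solution is a Wronskian.} Choose monic polynomials $p,q$ with roots in $K$ such that $pm_-$ and $qm_-^*$ are polynomials in $\lambda$. By \eqref{E:dual},
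\[
P=\mathcal W_-\,p(\partial),\qquad Q=q(\partial)\,\mathcal W_-^{-1}
\]
are differential operators, and $QP=q(\partial)p(\partial)$. So $\ker P$ consists of exponential polynomials in $x_1$ with exponents in $K$. Because $P$ intertwines the free pair with \eqref{E:Lax}, its kernel is transported by the free flows. It thus has a basis $\langle\mu_i,e^{\theta(x,\cdot)}\rangle$, $1\le i\le N$, where the $\mu_i$ are real distributions supported in $K$. Put
\[
D(h)=\det\big[\langle\mu_i,\lambda^{j-1}h\rangle\big]_{1\le i,j\le N}.
\]
The Wronskian $\tau=D(e^\theta)$ has no zeros. The second coefficient of $P$ gives $w_1=-\partial\ln|\tau|+\mathrm{const}$. Hence $u=2\partial^2\ln|\tau|$ and $v=2\partial\partial_{x_2}\ln|\tau|$.

\step{The minors have one sign.} For $h=\prod_i(z_i-\lambda)/(z_i'-\lambda)$, the Fay addition formula for Wronskian $\tau$-functions \cite{HB21} states that the left side of \eqref{E:minors} equals
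\[
\frac{D(he^\theta)}{D(e^\theta)}\prod_i\frac{p(z_i')}{p(z_i)} .
\]
(The kernel in that formula is our $\widehat\Omega$, since \eqref{E:Omega-x} has only one solution in negative powers of $\lambda$ and $\mu$.) By Lemma \ref{L:minors} and \eqref{E:dense},
\be\label{E:sign}
D(e^f)/D(1)\ge0\qquad\text{for every real polynomial }f .
\ee

Suppose derivatives of $\delta_\kappa$ occur in the $\mu_i$, and let $r\ge1$ be the highest order. Take a real polynomial $\gamma$ which agrees with $(\lambda-\kappa)^r$ to high order at $\kappa$ and vanishes to high order on the rest of $K$. Then $e^{s\gamma}\mu_i=\mu_i+sc_i\delta_\kappa$. After a change of basis, $c_1\ne0$ and $c_2=\cdots=c_N=0$. The function $s\mapsto D(e^{x_1\lambda+s\gamma})$ is affine and, by \eqref{E:sign}, does not change sign. So its slope vanishes for all $x_1$. This slope is $c_1$ times the Wronskian formed from $\delta_\kappa,\mu_2,\dots,\mu_N$. Hence $\delta_\kappa$ lies in the span of the $\mu_i$.

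It follows that $D(h)$ is a constant times $h(\kappa)\widetilde D(h)$, where $\widetilde D$ is a determinant of the same kind of size $N-1$. Replacing $D$ by $\widetilde D$ preserves $(u,v)$ and \eqref{E:sign}. After finitely many such steps, $\mu_i=\sum_jA_{ij}\delta_{\kappa_j}$ with $\kappa_1<\cdots<\kappa_M$. By the Cauchy-Binet formula,
\[
D(e^f)=\sum_{|I|=N}\Delta_I(A)\prod_{i,j\in I,\ i<j}(\kappa_j-\kappa_i)\ \exp\sum_{i\in I}f(\kappa_i).
\]
Choosing $f$ large at the $\kappa_i$ with $i\in I$, and zero at the others, \eqref{E:sign} shows that all nonzero minors have the same sign. Changing the sign of a row if necessary, we obtain \eqref{E:soliton}.

Lemma \ref{L:soliton}(a) allows us to take the parameters in $\mathcal K$. This completes the induction on the type. The same lemma gives the converse implication.
\end{proof}

\end{document}
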